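\documentclass[11pt,a4paper]{article}
\usepackage[total={6.6in,9.6in]}{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Sym}{\mathfrak S}\newcommand{\Alt}{\mathfrak A}
\newcommand{\p}{\mathfrak p}\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\rk}{rank}

\title{Counting Artin representations by conductor}
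\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that there are $O_n(X^{C\log 2n})$ Artin representations of $\Q$ of dimension $n$ and conductor at most $X$, where $C$ is an absolute constant. The main step is an upper bound for the number of fields with an arbitrary prescribed Galois group $G$. Its exponent is $O(\lambda+\sqrt\lambda)$, where $\lambda$ is at most $\log(2|G|)$ times the exponent predicted by Malle. We deduce bounds with logarithmic exponent for algebraic tori and for arbitrary extensions of a simple $\Q$-algebra.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

Number fields of degree $n$ and discriminant at most $X$ are expected to number about $c_nX$, and Malle \cite{Mal} has made a prediction for each Galois group. For large $n$, the known upper bounds are far from these conjectures. Schmidt's exponent $(n+2)/4$ \cite{Sch} was lowered by Ellenberg and Venkatesh \cite{EV}, by Couveignes \cite{Cou}, and then to $O((\log n)^2)$ by Lemke Oliver and Thorne \cite{LOT}. Lemke Oliver \cite{LO1,LO2} obtained better exponents for many Galois groups.

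Other counting problems depend on such bounds. Gundlach and Seguin \cite{GS} ask for the number of extensions of a simple $\Q$-algebra with given degree and bounded discriminant. They count the inner Galois extensions and reduce the outer ones to number fields. For $n$-dimensional tori ordered by conductor, Lee \cite{Lee} recently obtained the exponent $\exp(O((\log n)^2))$.

Fields and tori both give rise to \emph{Artin representations}, that is, continuous complex representations of the absolute Galois group. There are finitely many of these with given dimension and conductor \cite{ABCZ}. Their number has been studied mostly in dimension at most three, see for example \cite{Duk,MV,Les,Roh}.

\subsection{Focus of this work}

\begin{question}\label{qn}
How many isomorphism classes of Artin representations of dimension $n$ have conductor at most $X$?
\end{question}

Our main result, Theorem~\ref{thm:artin}, bounds this number by
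\[
O_n\bigl(X^{C\log 2n}\bigr),\qquad C\text{ an absolute constant},
\]
unconditionally and with no restriction on the image or on the field of definition. Even for permutation representations, this exponent grows more slowly than that of \cite{LOT}. We do not reach an exponent independent of $n$. Our constant $C$ is also large, so the result is of interest only for large $n$.

\subsubsection{Fields with prescribed Galois group.}

For a transitive group $G\subseteq\Sym_m$ with $m\ge2$, define $\lambda(G)$ by
\begin{equation}\label{eq:lambda}
\sum_{g\in G\setminus\{1\}}e^{-\lambda(G)\ind(g)}=\tfrac12,
\end{equation}
where $\ind(g)$ is $m$ minus the number of cycles of $g$. Malle's exponent $a(G)=1/\min_{g\neq1}\ind(g)$ satisfies $a(G)\log2\le\lambda(G)\le a(G)\log(2|G|)$. In Section~\ref{sn:fields}, we bound the number of fields with group $G$ with the exponent $O(\lambda(G)+\sqrt{\lambda(G)})$. The square root is what Question~\ref{qn} requires: a primitive representation of dimension $n$ may be cut out only by fields of degree about $n^2$ or more.

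The proof attaches a lattice to each field and covers the union of these lattices by small cubes. Poisson summation shows that many cubes are needed if there are many fields. Auxiliary polynomials show that few cubes suffice.

Several ingredients have a history. Tuples of integers were used to count fields in \cite{EV}, and small polynomials vanishing at such tuples in \cite{Cou}. Choosing auxiliary polynomials box by box is the idea of the determinant method \cite{BP,HB}. Applying the law of large numbers to weights of monomials is standard in Diophantine approximation, see \cite{FW}.

\subsubsection{Primitive linear groups.}

Nikolov and Pyber \cite{NP} showed that a finite subgroup of $\GL_n(\C)$ has a permutation representation of degree $O(n^2)$ with abelian kernel. In Section~\ref{sn:groups}, we prove a version for primitive groups which also compares discriminants with conductors. Only this step uses the classification of finite simple groups.

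\subsubsection{Artin representations.}

In Section~\ref{sn:artin}, we combine these results with class field theory to prove Theorem~\ref{thm:artin}. We then treat tori and the general counting problem of \cite{GS}.

\subsection{Preliminaries and notation}

We take $\overline\Q\subseteq\C$. For a number field $K$, we write $\Gamma_K$ for its absolute Galois group, $D_K$ for the absolute value of its discriminant, $\mathfrak d_K$ for its different, and $\|\mathfrak a\|$ for the norm of an ideal. The Artin conductor of $\rho$ is $\ff(\rho)$. Fields and representations are counted up to isomorphism.

If a prime is tamely ramified with inertia generated by the permutation $g$, its exponent in the discriminant is $\ind(g)$. The exponent of any prime in the discriminant or the different is bounded in terms of the degree over $\Q$.

For a real or complex vector $z$, we denote by $|z|$ its sup norm. \emph{Constants implied by $O(\cdot)$ in an exponent are always absolute.}

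\section{Fields with prescribed Galois group}\label{sn:fields}

This section is devoted to Theorem~\ref{thm:fields}, which is stated in Subsection~\ref{ss:main} after three lemmas. In Subsection~\ref{ss:geom}, we replace fields by lattices. We bound the covering number of their union from below in Subsection~\ref{ss:pairs} and from above in Subsections~\ref{ss:aux} and~\ref{ss:cover}. Subsection~\ref{ss:cors} contains the special cases needed later.

\subsection{General facts about lattices and polynomials}

Call a lattice in $\R^m$ \emph{balanced} if it has a basis whose matrix and inverse matrix have entries $O_m(1)$. The first lemma is a classical use of Gaussian elimination.

\begin{lemma}\label{lem:balance}
Let $\Lambda\subseteq\R^m$ be a lattice with successive minima $\mu_1\le\dots\le\mu_m$. There is a diagonal matrix $A$, whose entries are the $\mu_j$ in some order, such that $A^{-1}\Lambda$ is balanced.
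\end{lemma}

\begin{proof}
A reduced basis gives $\Lambda=E\Delta\Z^m$, where $\Delta=\mathrm{diag}(\mu_j)$ and $E^{\pm1}$ are bounded. Elimination with row pivoting gives $E=\Pi LU$, where $\Pi$ is a permutation matrix, $L$ is bounded and lower unipotent, and $U$ is upper triangular. Then $U^{\pm1}$ are bounded. With $A=\Pi\Delta\Pi^{-1}$, we have
\[
A^{-1}\Lambda=\Pi\,(\Delta^{-1}L\Delta)\,(\Delta^{-1}U\Delta)\,\Z^m.
\]
The unipotent matrix $\Delta^{-1}L\Delta$ is bounded because the $\mu_j$ increase. The matrix $\Delta^{-1}U\Delta$ is upper triangular with diagonal entries of size $\asymp1$, so integral column operations make it bounded.
\end{proof}

Consider polynomials of degree at most $\kappa$ in $N$ variables. We put
\[
M=\binom{N+\kappa}{N},\qquad \kappa'=\frac{\kappa}{N+1}.
\]

\begin{lemma}\label{lem:lln}
Let $u\in[0,1]^N$, $U=\sum u_j$, $0<\eps\le\frac12$ and $t>0$. Among the $M$ monomials $x^\nu$, the proportion satisfying
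\[
|u\cdot\nu-U\kappa'|>(2\eps U+2t/\eps)\,\kappa'
\]
is at most $2e^{-t}+O_N(1/\kappa)$.
\end{lemma}

\begin{proof}
Each of the two tails is cut out of a simplex by a half-space. Up to an error $O_N(1/\kappa)$, we may therefore replace $\nu/\kappa$ by a uniform point of the unit simplex. Such a point has coordinates $E_j/(E_0+\dots+E_N)$, where the $E_j$ are independent exponential variables of mean $1$.

Put $u_0=0$, $h=2\eps U+2t/\eps$ and $\vartheta=(U\pm h)/(N+1)$. The tails are the events $\pm\sum_{j=0}^N(u_j-\vartheta)E_j>0$. Each is empty unless $\vartheta\in[0,1]$, and in that case
\[
\pm\sum(u_j-\vartheta)=-h,\qquad \sum(u_j-\vartheta)^2\le U+\vartheta(\pm h-U)\le U+h.
\]
We use Markov's inequality and the bound $-\log(1-y)\le y+y^2$ for $|y|\le\frac12$. The probability of each tail is at most
\[
\prod_{j=0}^N\bigl(1\mp\eps(u_j-\vartheta)\bigr)^{-1}\le e^{-\eps h+\eps^2(U+h)}\le e^{-\eps h/2+\eps^2U}=e^{-t}.\qedhere
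\]
\end{proof}

A \emph{$\theta$-cell} is a cube $\theta(n+[0,1)^N)$ with $n\in\Z^N$.

\begin{lemma}\label{lem:fat}
Let $N\ge768$ and let $\kappa$ be large in terms of $N$. Let $\mathcal U$ be a space of complex polynomials of degree at most $\kappa$, with $\dim\mathcal U\ge M/3$. Let $Y\subseteq\C^N$ be the common zero set of their partial derivatives of order at most $7\kappa/8$. For $0<\theta\le\eta$, the points of $Y$ in any real cube of side $\eta$ meet $O_{N,\kappa}((\eta/\theta)^{N/4})$ $\theta$-cells.
\end{lemma}

\begin{proof}
Inside a cube of side $\eta$, a real algebraic set of dimension $s$ defined in degree at most $\kappa$ meets $O_{N,\kappa}((\eta/\theta)^s)$ $\theta$-cells \cite[Chapter~5]{YC}. It is therefore enough to show $\dim Y\le N/4$.

Suppose that $Y$ has dimension $s>N/4$ at a smooth point. Choose affine coordinates centered there in which the tangent space is $z_{s+1}=\dots=z_N=0$. Locally, every element of $\mathcal U$ lies in the $(\lfloor7\kappa/8\rfloor+1)$-th power of the ideal of $Y$. Its lowest homogeneous part thus involves only monomials of degree $>7\kappa/8$ in $z_{s+1},\dots,z_N$, hence of degree $<\kappa/8\le s\kappa'/2$ in $z_1,\dots,z_s$.

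Apply Lemma~\ref{lem:lln} to the indicator vector of $\{1,\dots,s\}$, with $\eps=\frac18$ and $t=3$. Since $s/4+48\le s/2$, there are at most $(2e^{-3}+O_N(1/\kappa))M<M/3$ such monomials. But the lowest homogeneous parts span a space of dimension $\dim\mathcal U$, a contradiction.
\end{proof}

\subsection{Notation and main theorem}\label{ss:main}

We fix a transitive group $G\subseteq\Sym_m$ with $m\ge2$. A \emph{$G$-field} is a number field $K$ of degree $m$ with a numbering $\sigma_1,\dots,\sigma_m$ of its complex embeddings such that $\Gamma_\Q$ permutes them through a homomorphism $\varphi:\Gamma_\Q\to G$. We do not require $\varphi$ to be surjective. For $p\nmid|G|$, let $g_p$ generate the image of an inertia group at $p$.

\begin{definition}
A \emph{weight} is a function $w:G\to\R_{\ge0}$ such that $w(1)=0$, the value $w(g)$ depends only on the conjugacy class of $\langle g\rangle$, and $\sum_{g\ne1}e^{-w(g)}\le\frac12$. The corresponding \emph{height} of a $G$-field is
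\[
H_w(K)=\prod_{p\nmid|G|}p^{w(g_p)}.
\]
\end{definition}

\begin{theorem}\label{thm:fields}
Let $w$ be a weight and let $\lambda\ge\frac1m\log|G|$. For $X\ge1$, the number of $G$-fields $K$ with $D_K\le X$ and $H_w(K)\le X^\lambda$ is
\[
\ll_{G,w,\lambda}X^{O(\lambda+\sqrt\lambda)}.
\]
\end{theorem}

The proof uses the parameters
\[
r=\lceil10^8(1+\lambda)\rceil,\qquad \eps=\sqrt{\lambda/r},\qquad N=mr,
\]
and the scales
\[
R=X^{1/m},\qquad B=R^{12},\qquad \eta=R^{-500\eps},\qquad\theta=\eta^5.
\]
They satisfy
\begin{equation}\label{eq:param}
\eps\le10^{-4},\qquad \eps^2N=\lambda m\ge\log|G|,\qquad \theta\ge R^{-1}.
\end{equation}
We fix an integer $\kappa$ which is large in terms of $G,w,\lambda$, and then assume that $X$ is large. Until the end of the proof, constants implied by $\ll$ may depend on $G,w,\lambda,\kappa$.

\subsection{Geometric formulation of the counting problem}\label{ss:geom}

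For a $G$-field $K$, put $\iota(\alpha)=(\sigma_j(\alpha))_j\in\C^m$. Writing $x^g=(x_{g(j)})_j$, we have
\begin{equation}\label{eq:galois}
\tau(\iota(\alpha))=\iota(\alpha)^{\varphi(\tau)}\qquad(\tau\in\Gamma_\Q).
\end{equation}
Let $c\in G$ be the image of complex conjugation. Define coordinates $y$ on $\C^m$ by $y_j=x_j$ if $c(j)=j$, and by
\[
y_j=\frac{x_j+x_{j'}}{\sqrt2},\qquad y_{j'}=\frac{x_j-x_{j'}}{i\sqrt2}\qquad\text{if }j<j'=c(j).
\]
These coordinates are real on $\iota(K)$, and they turn the trace form into a pairing $\sum\pm y_jy'_j$. We use this pairing for dual lattices and Fourier transforms.

The Euclidean successive minima of $y(\iota(\mathcal O_K))$ are at least $1$ and have product $\asymp D_K^{1/2}$. They are $\ll D_K^{1/m}$ by \cite[Theorem~3.1]{BST}. Apply Lemma~\ref{lem:balance} and round the entries up to powers of $2$. This gives a matrix $A=\mathrm{diag}(a_j)$ with
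\[
1\le a_j\ll R,\qquad a_1\cdots a_m\asymp D_K^{1/2},
\]
for which the mutually dual lattices
\[
\Lambda_K=A\,y(\iota(\mathfrak d_K^{-1})),\qquad \Lambda_K^\vee=A^{-1}y(\iota(\mathcal O_K))
\]
are balanced.

There are $\ll(\log X)^m$ possible pairs $(c,A)$. We fix one, together with a family $\mathcal F$ of pairwise non-isomorphic fields which satisfy the conditions of the theorem and have this pair. We will show that
\begin{equation}\label{eq:goal}
|\mathcal F|\ll\eta^{-2N}=X^{1000\eps r}.
\end{equation}
Since $\eps r=\sqrt{\lambda r}=O(\lambda+\sqrt\lambda)$, this implies Theorem~\ref{thm:fields}. To prove \eqref{eq:goal}, we estimate the number $\mathcal N$ of $\theta$-cells meeting
\[
\bigcup_{K\in\mathcal F}\Lambda_K^r\cap[-B,B]^N.
\]

\subsection{Distinct fields have few close points}\label{ss:pairs}

\begin{lemma}\label{lem:pairs}
For distinct $K,K'\in\mathcal F$, there are $\ll B^m\theta^{m/2}$ pairs $(z,z')\in\Lambda_K\times\Lambda_{K'}$ with $|z|\le B$ and $|z-z'|\le\theta$.
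\end{lemma}

\begin{proof}
Choose a Schwartz function $\psi\ge0$ on $\R^m$ which is at least $1$ on $[-1,1]^m$ and whose Fourier transform is supported in that cube. By Poisson summation, the number of pairs is at most
\[
\sum_{z,z'}\psi\Bigl(\frac zB\Bigr)\psi\Bigl(\frac{z-z'}\theta\Bigr)
\ll B^m\theta^m\,|\mathcal S|,
\]
where $\mathcal S$ is the set of $(\xi,\xi')\in\Lambda_K^\vee\times\Lambda_{K'}^\vee$ with $|\xi'|\le\theta^{-1}$ and $|\xi-\xi'|\le B^{-1}$. Each $\xi'$ occurs in $O(1)$ such pairs. If the $\xi'$ which occur span a space of dimension at most $m/2$, then $|\mathcal S|\ll\theta^{-m/2}$ and we are done.

Otherwise, choose $s>m/2$ pairs in $\mathcal S$ whose second entries are linearly independent. They come from elements $\beta_1,\dots,\beta_s\in\mathcal O_K$ and $\beta'_1,\dots,\beta'_s\in\mathcal O_{K'}$ with
\[
|\iota(\beta_i)|,\ |\iota(\beta'_i)|\ll R^2,\qquad|\iota(\beta_i)-\iota(\beta'_i)|\ll R/B.
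\]
For a monomial $F$ of degree at most $6$, the integers $\Tr F(\beta)$ and $\Tr F(\beta')$ differ by $\ll R^{11}/B=R^{-1}$, so they are equal.

The products $\beta'_i\beta'_j$ span $K'$. Indeed, let $V$ be the span of the $\beta'_i$. If $\gamma\ne0$ were orthogonal to all these products for the trace form, then $\gamma V$ and $V$ would be orthogonal subspaces of dimension greater than $m/2$.

On the space of quadratic forms in $s$ variables over $\Q$, the pairing
\[
(F_1,F_2)\mapsto\Tr (F_1F_2)(\beta)=\Tr (F_1F_2)(\beta')
\]
therefore has rank $m$. Hence evaluation at $\beta$ and evaluation at $\beta'$ are both surjective, and both have the radical of this pairing as kernel. The resulting linear bijection $K'\to K$ preserves $\Tr(xy)$ and $\Tr(xyz)$. As the trace form is nondegenerate, it preserves multiplication. This contradicts $K\not\simeq K'$.
\end{proof}

There are $\asymp|\mathcal F|B^N$ pairs $(K,z)$ with $K\in\mathcal F$ and $z\in\Lambda_K^r\cap[-B,B]^N$. By Lemma~\ref{lem:pairs}, applied to each of the $r$ components, the number of ways to choose two of them in a common $\theta$-cell is $\ll|\mathcal F|B^N+|\mathcal F|^2B^N\theta^{N/2}$. The Cauchy--Schwarz inequality gives
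\begin{equation}\label{eq:lower}
\mathcal N\gg B^N\min\bigl(|\mathcal F|,\theta^{-N/2}\bigr).
\end{equation}

\subsection{Setting up the auxiliary polynomials}\label{ss:aux}

Extend $\iota$, $y$, $A$ and the action of $G$ componentwise to $r$-tuples. We thus have three systems of coordinates on $\C^N$, namely $x$, $y$ and $z=Ay$, where now $A=\mathrm{diag}(a_1,\dots,a_N)$. For a polynomial $F(x)$ and $g\in G$, let $F_g(z)$ be the polynomial $F(x^g)$ written in the coordinates $z$.

Let $\zeta=e^{2\pi i/|G|}$. For $g\in G$, the discrete Fourier transform on each cycle gives a basis $\ell_{g,1},\dots,\ell_{g,N}$ of linear forms with
\[
\ell_{g,j}(x^g)=e^{-2\pi i\,u_{g,j}}\,\ell_{g,j}(x),\qquad 0\le u_{g,j}<1.
\]
Its matrix has entries in $\Z[\zeta]$ and is invertible over $\Z[\zeta,1/|G|]$. A cycle of length $l$ contributes the values $0,\frac1l,\dots,\frac{l-1}l$, so $\sum_ju_{g,j}=\frac r2\ind(g)$.

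Put $T=(a_1\cdots a_N)^{-\kappa'}R^{24\eps\kappa}$. Let $\mathcal W$ be the space of complex polynomials $F$ of degree at most $\kappa$ which satisfy the following conditions for all $g\in G$:
\begin{itemize}
\item[(I)] in the coordinates $\ell_g$, the polynomial $F$ involves only monomials $\ell_g^\nu$ with
\[
u_g\cdot\nu\le\Bigl(\frac r2\ind(g)+\eps r\ind(g)+\frac{8w(g)}\eps\Bigr)\kappa';
\]
\item[(II)] in the coordinates $y$, the polynomial $F(x^g)$ involves only monomials $y^\nu$ with $a^{-\nu}\le T$.
\end{itemize}

\begin{lemma}\label{lem:W}
For $H\ge1$, the space $\mathcal W$ contains $\gg H^{M/2}$ polynomials of $\Z[x]$ with coefficients of absolute value at most $H/2$.
\end{lemma}

\begin{proof}
Condition (I) is empty for $g=1$. By Lemma~\ref{lem:lln} with $t=4w(g)$, the conditions (I) together have codimension at most
\[
\Bigl(2\sum_{g\ne1}e^{-4w(g)}+O(1/\kappa)\Bigr)M\le\bigl(\tfrac18+O(1/\kappa)\bigr)M.
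\]
For (II), use the same lemma with $u_j=\log a_j/\log R^2\in[0,1]$ and $t=5\eps^2N$. The permitted deviation is at most $12\eps N\kappa'\le12\eps\kappa$, and every monomial within this deviation has $a^{-\nu}\le T$. By \eqref{eq:param}, we have $2|G|e^{-t}\le\frac18$. So the conditions (II) also have codimension at most $(\frac18+O(1/\kappa))M$, and $\dim\mathcal W\ge M/2$.

Each condition (II) is defined over $\Q$, because the $y_j$ are multiples of rational linear forms. An automorphism sending $\zeta$ to $\zeta^k$ takes condition (I) for $g^k$ to condition (I) for $g$. Hence $\mathcal W$ is defined over $\Q$. Finally, $\mathcal W$ depends on $X$ and $A$ only through a set of monomials. It therefore belongs to a fixed finite list of spaces, and $\mathcal W\cap\Z[x]$ has a bounded basis.
\end{proof}

The next lemma is a Liouville inequality. Condition (I) makes the denominators at the ramified primes almost equal to $T^{-1}$.

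\begin{lemma}\label{lem:liouville}
Let $F\in\mathcal W\cap\Z[x]$, $K\in\mathcal F$ and $z\in\Lambda_K^r$. Suppose that some derivative of $F_1$ of order $s\ge0$ is nonzero at $z$. Then, for some $g\in G$, some derivative of $F_g$ of order $s$ has absolute value $\gg TR^{-33\eps\kappa}$ at $z$.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_N$ be a bounded basis of $\Lambda_K^r$. Let $\alpha_0,\dots,\alpha_N\in(\mathfrak d_K^{-1})^r$ correspond to $z,b_1,\dots,b_N$. The polynomial
\[
F\Bigl(\iota(\alpha_0)+\sum_{i=1}^Nt_i\,\iota(\alpha_i)\Bigr)=F_1\Bigl(z+\sum_{i=1}^Nt_ib_i\Bigr)
\]
has a nonzero coefficient $\gamma\in\overline\Q$ in degree $s$. By \eqref{eq:galois}, each conjugate of $\gamma$ is the corresponding coefficient of $F_g(z+\sum t_ib_i)$ for some $g$. It suffices to find a large conjugate.

Let $v$ be a valuation of $\overline\Q$ with $v(p)=1$, where $p\nmid|G|$, and put $\varpi=p^{1/|G|}$. Choose $\tau$ in the inertia group of $v$ with $\tau(\varpi)=\zeta\varpi$. Then $\tau$ fixes $\zeta$, and $g=\varphi(\tau)$ generates the image of inertia. We claim that $\beta=\ell_{g,j}(\iota(\alpha_i))$ satisfies
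\[
v(\beta)\ge-u_{g,j}.
\]
Assume $\beta\ne0$ and write $v(\beta)=k/|G|$ with $k\in\Z$. The element $\tau$ fixes the residue of the unit $\beta/\varpi^k$, and $\tau(\beta)=e^{-2\pi iu_{g,j}}\beta$. Hence $v(\beta)\equiv-u_{g,j}\pmod\Z$. As $p$ is tame, every conjugate of an element of $\mathfrak d_K^{-1}$ has valuation greater than $-1$. Thus $v(\beta)>-1$, which proves the claim.

Expanding $F$ in the coordinates $\ell_g$, we see that $-v(\gamma)$ is at most the bound in (I) for $g_p$. Above the primes dividing $|G|$, we have $-v(\gamma)\le O(1)$. By the product formula, some conjugate of $\gamma$ has absolute value
\[
\gg\Bigl(D_K^{r/2+\eps r}H_w(K)^{8/\eps}\Bigr)^{-\kappa'}\ge D_K^{-r\kappa'/2}X^{-9\eps r\kappa'}\gg TR^{-33\eps\kappa}.
\]
Here we used $\lambda=\eps^2r$, $X^{r\kappa'}\le R^\kappa$ and $a_1\cdots a_N\asymp D_K^{r/2}$.
\end{proof}

\subsection{Covering the lattices}\label{ss:cover}

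\begin{proposition}\label{prop:cover}
Let $z_0\in[-B,B]^N$. The points $z\in\bigcup_{K\in\mathcal F}\Lambda_K^r$ with $|z-z_0|\le\eta$ meet $\ll(\eta/\theta)^{N/4}$ $\theta$-cells.
\end{proposition}

\begin{proof}
Put $H=R^{\eps\kappa}$, and consider $F\in\mathcal W\cap\Z[x]$ with coefficients bounded by $H$. By (II), the coefficients of every $F_g$ are $\ll HT$. Its Taylor coefficients of order $j$ at $z_0$ are therefore $\ll HTB^{\kappa-j}$.

Call such a coefficient \emph{low} if $j<(1-\eps)\kappa$. By \eqref{eq:param}, we have $|G|(1-\eps)^N\le2^{1-1/\eps}<\eps/400$. The total number of low coefficients of the $F_g$ is thus
\[
|G|\bigl((1-\eps)^N+O(1/\kappa)\bigr)M\le\eps M/200.
\]
Each is a complex number of size $\ll TR^{13\kappa}$. Divide the ranges of their real and imaginary parts into intervals of length $TR^{-\kappa}$. This produces $\ll R^{28\kappa\eps M/200}\le H^{M/7}$ boxes.

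By Lemma~\ref{lem:W}, one box receives $\gg H^{5M/14}$ polynomials. Subtracting one of them from the others, we obtain $\gg H^{5M/14}$ polynomials in $\mathcal W\cap\Z[x]$ whose coefficients are bounded by $H$ and whose low coefficients are all $\ll TR^{-\kappa}$. A space of dimension $u$ contains at most $(2H+1)^u$ integer points bounded by $H$. The span $\mathcal U$ of our polynomials therefore has dimension at least $M/3$.

Let $F$ be one of these polynomials and let $|z-z_0|\le\eta$. We have $(1-\eps)\kappa-7\kappa/8\ge\kappa/9$. By Taylor's formula, every derivative of $F_g$ of order at most $7\kappa/8$ has at $z$ the size
\[
\ll TR^{-\kappa}+HTB^{\eps\kappa}\eta^{\kappa/9}\ll TR^{-42\eps\kappa}.
\]
If $z\in\Lambda_K^r$ for some $K\in\mathcal F$, then Lemma~\ref{lem:liouville} forces all these derivatives of $F_1$ to vanish at $z$, since $X$ is large. We conclude by applying Lemma~\ref{lem:fat} to $\mathcal U$ in the coordinates $z$.
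\end{proof}

Cover $[-B,B]^N$ by $\ll(B/\eta)^N$ cubes of side $\eta$. As $\theta=\eta^5$, Proposition~\ref{prop:cover} gives $\mathcal N\ll B^N\eta^{-2N}$. Comparing with \eqref{eq:lower}, we find
\[
\min\bigl(|\mathcal F|,\eta^{-5N/2}\bigr)\ll\eta^{-2N}.
\]
Since $\eta\to0$ as $X\to\infty$, this proves \eqref{eq:goal} and Theorem~\ref{thm:fields}.\qed

\subsection{Counting by discriminant and by ramified primes}\label{ss:cors}

\begin{corollary}\label{cor:disc}
The number of $G$-fields with $D_K\le X$ is $\ll_GX^{O(\lambda(G)+\sqrt{\lambda(G)})}$. In particular, the number of fields of degree $m\ge2$ with $D_K\le X$ is $\ll_mX^{O(\log m)}$.
\end{corollary}

\begin{proof}
Take $\lambda=\lambda(G)$ and $w=\lambda\cdot\ind$, so that $H_w(K)\le D_K^\lambda$. Equation~\eqref{eq:lambda} gives $e^{\lambda m}\ge2(|G|-1)\ge|G|$, so Theorem~\ref{thm:fields} applies. The identity $\sum_{g\in\Sym_m}x^{\ind(g)}=\prod_{j=1}^{m-1}(1+jx)$, evaluated at $x=m^{-3}$, shows that $\lambda(\Sym_m)\le3\log m$.
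\end{proof}

\begin{corollary}\label{cor:ram}
Let $P\subseteq\Sym_m$ be transitive with $m\ge2$, let $k\ge1$, and put $b=\log(3k|P|)$. Consider the fields $L$ having a subfield $K$ of degree $k$ such that $L/K$ has degree $m$, its Galois closure has group $P$, and
\[
D_K\prod_{\p\text{ ramified in }L/K}\|\p\|\le Y.
\]
Their number is $\ll_{k,P}Y^{O(b+\sqrt{mb})}$.
\end{corollary}

\begin{proof}
Each $L$ is a $G$-field for $G=P\wr\Sym_k\subseteq\Sym_{km}$. Let $s(g)$ be the number of blocks which $g$ does not fix pointwise. At most $(k|P|)^s$ elements have $s(g)=s$, so $w=b\cdot s$ is a weight.

Let $p\nmid|G|$. The element $g_p$ moves at most $2v_p(D_K)$ blocks. The blocks which it stabilizes without fixing them pointwise come from primes $\p$ of $K$ that are unramified over $p$ and ramified in $L$. Each such $\p$ accounts for $f(\p/p)$ blocks. Hence $\prod_{p\nmid|G|}p^{s(g_p)}\le Y^2$.

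Since $\ind(g)\le m\,s(g)$, we get $D_L\ll Y^{2m}$ and $H_w(L)\le Y^{2b}$. Apply Theorem~\ref{thm:fields} with $X\asymp Y^{2m}$ and $\lambda=b/m\ge\frac1{km}\log|G|$.
\end{proof}

\section{Primitive linear groups}\label{sn:groups}

We now attach small permutation representations to a primitive linear group. Subsection~\ref{ss:facts} collects the results that we use, and Proposition~\ref{prop:groups} is proved in Subsection~\ref{ss:perm}. All implied constants in this section are absolute.

\subsection{General facts about linear groups}\label{ss:facts}

For $g\in\PGL_d(\C)$, let $\nu(g)$ be the least value of $\rk(\tilde g-1)$ over the lifts $\tilde g\in\GL_d(\C)$. This function is subadditive and invariant under inversion and conjugation. In particular, $\nu([g,x])\le2\nu(g)$. If $\tilde g$ is a lift of finite order, then
\begin{equation}\label{eq:trace}
|\Tr\tilde g|\ge d-2\nu(g).
\end{equation}

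Let $S$ be a nonabelian finite simple group with an irreducible complex projective representation of degree $f\ge2$ and character $\chi$. Call $S$ \emph{large alternating} if $S=\Alt_a$ with $a\ge100$. In that case $f\ge a-2$ \cite[Proposition~5.3.7]{KL}. We need three further facts.
\begin{itemize}
\item[(F1)] If $S$ is not large alternating, then $\log|\Aut S|\ll(\log f)^2$, and $\Aut S$ acts faithfully on a set of size $\ll f^2$.
\item[(F2)] There is an absolute $c<1$ such that, if $S$ is not large alternating, then $|\chi(\tilde y)|\le cf$ for every lift $\tilde y$ of finite order of an element $y\in S\setminus\{1\}$ \cite{Glu}.
\item[(F3)] If $\mathcal C$ is a nontrivial conjugacy class of $S$, then every element of $S$ is a product of $O(\log|S|/\log|\mathcal C|)$ elements of $\mathcal C$ \cite[Theorem~1.1]{LS}.
\end{itemize}
In (F1) and (F2), finitely many groups can be absorbed into the constants, so only groups of Lie type matter. The order bound in (F1) follows from the Landazuri--Seitz bounds \cite[Table~5.3.A]{KL}. These give $\log f\gg l\log q$ in rank $l$ over $\mathbb F_q$, whereas $\log|\Aut S|\ll l^2\log q$. The action in (F1) is on the $\Aut S$-conjugates of a parabolic subgroup of least index, see \cite[Section~2]{NP}.

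\subsection{Small permutation representations}\label{ss:perm}

For $P\subseteq\PGL_d(\C)$, let $\widetilde P$ be its preimage in $\GL_d(\C)$. A finite group $P$ is \emph{primitive} if $\C^d$ is an irreducible representation of $\widetilde P$ which is not induced from a proper subgroup.

\begin{proposition}\label{prop:groups}
Let $P\subseteq\PGL_d(\C)$ be finite and primitive. There are surjections $\pi_j:P\to P_j$ onto transitive groups $P_j\subseteq\Sym_{m_j}$, with $m_j\ge2$, and integers $d_j\ge2$, such that $\bigcap_j\ker\pi_j=1$ and $\sum_jd_j\le d$. Moreover, each $j$ satisfies one of the following:
\begin{itemize}
\item[(a)] $m_j\ll d_j^2$, $\log|P_j|\ll(\log d_j)^2$, and $\nu(g)\gg d$ whenever $\pi_j(g)\ne1$;
\item[(b)] $m_j\ll d_j$, and $\nu(g)\gg\dfrac d{m_j}\ind(\pi_j(g))$ for all $g\in P$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $N\ne1$ be normal in $P$. By Clifford's theorem, $\C^d$ is isotypic under $\widetilde N$. So $\widetilde N$ spans a full matrix algebra of some degree $d(N)\ge2$, and its center consists of the scalars. Let $C(N)$ be the image in $P$ of the centralizer of $\widetilde N$ in $\widetilde P$. This is a normal subgroup meeting $N$ trivially.

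Choose minimal normal subgroups $N_1,N_2,\dots$ of $P$ with $N_j\subseteq\bigcap_{i<j}C(N_i)$, until $\bigcap_jC(N_j)=1$. Put $d_j=d(N_j)$ and $P_j=P/C(N_j)$. The matrix algebras spanned by the $\widetilde N_j$ commute, so $\sum d_j\le\prod d_j\le d$.

Fix $j$ and write $N=N_j$ and $Q=P_j$. The group $Q$ contains $N$ and consists of automorphisms of $\widetilde N$ fixing the scalars. Such an automorphism which induces the identity on $N$ has the form $x\mapsto\psi(x)x$ for a character $\psi$ of $N$. If $N$ is nonabelian, it is perfect and $\psi=1$. If $N$ is abelian, the commutator pairing on $N$ is nondegenerate and the automorphism is inner. In both cases the centralizer of $N$ in $Q$ lies in $N$, so $N$ is the only minimal normal subgroup of $Q$. An action of $Q$ is therefore faithful as soon as $N$ acts nontrivially.

\medskip\noindent\emph{The case where $N$ is an elementary abelian $p$-group.}
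Every nonscalar $x\in\widetilde N$ is conjugate to $\omega x$ for some scalar $\omega\ne1$. Hence $\Tr x=0$, and the eigenspaces of $x$ have dimension at most $d/2$. By the first property, lifts of the elements of $N$ are linearly independent, so $|N|=d_j^2$. As $|Q|\le|N|\,|\Aut N|$, we have $\log|Q|\ll(\log d_j)^2$.

If $g\notin C(N)$, choose $x\in\widetilde N$ with $y=[\tilde g,x]\ne1$. Then $y\in\widetilde N$, and $2\nu(g)\ge\rk(y-1)\ge d/2$.

For $p=2$, let $Q$ act on the orbit of a nonscalar $x\in\widetilde N$ with $x^2=1$. This orbit has at most $2|N|$ elements, and $N$ acts nontrivially on it.

For odd $p$, let $Q$ act by conjugation on the set of automorphisms of $\widetilde N$ which fix the scalars and invert $N$. Central extensions of $N$ by $\C^\times$ are classified by their commutator pairings, and inversion preserves these. The set is thus nonempty and has $|N|$ elements. Conjugation by $x\in N$ multiplies each of them by the inner automorphism of $x^2$, so $N$ acts transitively. Hence (a) holds for every $p$.

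\medskip\noindent\emph{The case where $N=S_1\times\dots\times S_t$, with $S_i\simeq S$ nonabelian simple.}
The groups $\widetilde S_i$ commute, because a perfect group carries no nontrivial pairing into $\C^\times$. Each of them spans a semisimple algebra whose center is central in the span of $\widetilde N$, that is, a full matrix algebra. These algebras are conjugate, so they have a common degree $f\ge2$, and $d_j=f^t$. Moreover $Q\subseteq\Aut(S)\wr\Sym_t$.

Suppose first that $S$ is not large alternating. Then $Q$ acts on $t$ copies of the set in (F1), and we choose an orbit on which $N$ acts nontrivially. We get $m_j\ll tf^2\le d_j^2$ and $\log|Q|\ll t^2(\log f)^2=(\log d_j)^2$. If $\pi_j(g)\ne1$, then $g$ does not centralize $N$. For suitable $x\in N$, $i$ and $x'\in S_i$, the element $y=[[g,x],x']$ therefore lies in $S_i\setminus\{1\}$. By (F2) and \eqref{eq:trace}, we have $4\nu(g)\ge\nu(y)\gg d$. This proves (a).

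Suppose now that $S=\Alt_a$ with $a\ge100$. Then $Q\subseteq\Sym_a\wr\Sym_t$ is transitive on $m_j=at\ll f^t$ points. Let $h=\pi_j(g)\ne1$. Some block, say the $i$-th, contains at least $\ind(h)/t$ points moved by $h$. If $h$ stabilizes this block, put $g'=g$. Otherwise put $g'=[g,x]$, where $x\in S_i$ moves every point of the block. In both cases $\nu(g')\le2\nu(g)$, and $g'$ induces on the block a permutation $h'$ moving $s\ge\ind(h)/t$ points.

For a uniformly random $x\in S_i$, the permutations $h'$ and $xh'x^{-1}$ agree at a given point moved by $h'$ with probability $s/(a(a-1))\le\frac12$. So some $y=[g',x]\in S_i$ moves $s'\ge s/2$ points. As $y$ has at most $s'/2$ nontrivial cycles, its centralizer in $\Sym_a$ has order at most $(a-s')!\,a^{s'/2}$. Its class in $\Alt_a$ therefore has size at least
\[
\tfrac12(a/e)^{s'}a^{-s'/2}\ge\tfrac12a^{s'/4}.
\]
By (F3), every element of $S_i$ is a product of $O(a/s')$ conjugates of $y$. By Burnside's theorem on zeros of characters, some element of $\widetilde S_i$ has trace zero, and its image has $\nu\ge d/2$ by \eqref{eq:trace}. Hence
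\[
4\nu(g)\ge\nu(y)\gg\frac{ds'}a\gg\frac{d\ind(h)}{at},
\]
which proves (b).
\end{proof}

\section{Artin representations}\label{sn:artin}

We prove the main theorem in Subsection~\ref{ss:artin} and give two applications in Subsection~\ref{ss:app}.

\subsection{Counting Artin representations}\label{ss:artin}

\begin{theorem}\label{thm:artin}
There is an absolute constant $C$ with the following property. For every number field $F$, every $n\ge1$ and every $X\ge1$, the number of continuous representations $\rho:\Gamma_F\to\GL_n(\C)$ with $D_F^n\|\ff(\rho)\|\le X$ is
\[
\ll_{n,[F:\Q]}X^{C\log(2n[F:\Q])}.
\]
\end{theorem}

\begin{proof}
The representation of $\Gamma_\Q$ induced by $\rho$ has dimension $n[F:\Q]$ and conductor $D_F^n\|\ff(\rho)\|$. Its restriction to $\Gamma_F$ contains $\rho$, so it determines $\rho$ up to boundedly many choices. We may thus assume $F=\Q$. Conductors are multiplicative in direct sums. By a dyadic decomposition, which costs a factor $\ll(\log2X)^n$, we may also assume that $\rho$ is irreducible. Constants implied by $\ll$ now depend on $n$.

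Write $\rho=\mathrm{Ind}_K^\Q\,\tau$ with $k=[K:\Q]$ maximal, and let $d=n/k$. The projective image $P\subseteq\PGL_d(\C)$ of $\tau$ is primitive, and
\begin{equation}\label{eq:cond}
D_K^d\,\|\ff(\tau)\|\le X.
\end{equation}
By Corollary~\ref{cor:disc}, there are $\ll X^{O(\log2n)}$ choices for $K$.

\medskip\noindent\emph{The projective representation.}
Apply Proposition~\ref{prop:groups} to $P$. There are boundedly many possibilities for the groups $P_j\subseteq\Sym_{m_j}$, the integers $d_j$ and their types, so we fix them. The transitive action $\Gamma_K\to P_j$ defines an extension $L_j/K$ of degree $m_j$. If $g\in P$ lies in the image of an inertia group at $\p$, then $v_\p(\ff(\tau))\ge\nu(g)$.

In case (a), every prime ramified in $L_j/K$ thus has exponent at least an absolute positive multiple of $d$ in $\ff(\tau)$. By \eqref{eq:cond}, Corollary~\ref{cor:ram} applies with $Y=X^{O(1/d)}$ and $b=O(\log2k+(\log d_j)^2)$. Since $m_j=O(d_j^2)$, we have $b+\sqrt{m_jb}=O(d_j\log2n)$, with absolute constants.

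In case (b), the exponent of a tame prime $\p$ in the discriminant of $L_j/K$ is at most an absolute multiple of $(m_j/d)\,v_\p(\ff(\tau))$. By \eqref{eq:cond}, we get $D_{L_j}\ll X^{O(d_j/d)}$. The field $L_j$ has degree $km_j=O(n)$, and we apply Corollary~\ref{cor:disc}.

In both cases, there are $\ll X^{O((d_j/d)\log2n)}$ choices for $L_j$. As $\sum d_j\le d$, there are $\ll X^{O(\log2n)}$ choices for all the $L_j$ together, including the embeddings of $K$. The compositum of their Galois closures over $K$ has bounded degree, and it is the fixed field of the kernel of $\Gamma_K\to P$. A finite group has finitely many projective representations of degree $d$. Hence the $L_j$ determine the projective class of $\tau$ up to boundedly many choices.

\medskip\noindent\emph{The twists.}
Fix $K$ and a projective class, with a representative $\tau_0$ satisfying \eqref{eq:cond}. Every other such representative is $\tau=\tau_0\otimes\chi$ for a character $\chi$ of finite order. This character is trivial on every upper ramification group on which both $\tau$ and $\tau_0$ are trivial. So $\ff(\chi)$ divides $\ff(\tau)\ff(\tau_0)$ and has norm at most $X^2$.

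There are $\ll X^3$ ideals $\mathfrak a$ of norm at most $X^2$. The narrow ray class group modulo each of them has order at most $2^kh_K\|\mathfrak a\|\ll X^3$, as the class number satisfies $h_K\ll D_K$. There are therefore $\ll X^6$ choices for $\chi$. Multiplying the three counts proves the theorem.
\end{proof}

\subsection{Tori and simple algebras}\label{ss:app}

\begin{corollary}
The number of $n$-dimensional tori over $\Q$ with Artin conductor at most $X$ is $\ll_nX^{O(\log2n)}$.
\end{corollary}

\begin{proof}
A torus is a conjugacy class of continuous homomorphisms $\Gamma_\Q\to\GL_n(\Z)$, and the associated Artin representation determines the kernel. The group $\GL_n(\Z)$ has finitely many conjugacy classes of finite subgroups. So each representation counted in Theorem~\ref{thm:artin} comes from $O_n(1)$ tori.
\end{proof}

Finally, let $K$ be a finite-dimensional simple $\Q$-algebra. As in \cite{GS}, an extension of $K$ of degree $n$ is a simple $\Q$-algebra $L\supseteq K$ with $\dim_\Q L=n\dim_\Q K$. Its discriminant is $d(L/K)=d(L/\Q)/d(K/\Q)^n$, where $d(\cdot/\Q)$ is the absolute discriminant of a maximal order. The following bound covers all extensions, including those which are neither inner nor outer.

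\begin{corollary}
Suppose that $K$ has dimension $m^2$ over its center $F$. The number of extensions $L/K$ of degree $n$ with $d(L/K)\le X$ is
\[
\ll_{K,n}X^{O(m^{-2}\log(2n[F:\Q]))}.
\]
\end{corollary}

\begin{proof}
Let $L$ have dimension $s^2$ over its center $Z$. There is a unital homomorphism from $K\otimes_\Q\C$ to the algebra of complex $s\times s$ matrices. Hence $s\ge m$ and $[Z:\Q]\le n[F:\Q]$. By \cite[Subsection~1.4]{GS},
\[
d(L/\Q)=D_Z^{s^2}\prod_\p\|\p\|^{s^2(1-1/s_\p)},
\]
where $s_\p$ is the local index of $L$ at $\p$. So $D_Z\ll X^{1/m^2}$, and the product of the primes ramified in $L/Z$ has norm $\ll X^{2/m^2}$.

Corollary~\ref{cor:disc} bounds the number of centers $Z$ as required. Given $Z$, the algebra $L$ is determined by its local invariants, which take at most $s$ values at each ramified place. By the divisor bound, this leaves $\ll X^{3/m^2}$ choices.

An embedding $K\to L$ makes $L$ a module over the semisimple algebra $K\otimes_\Q L^{\mathrm{op}}$. Isomorphic modules give embeddings which are conjugate under $L^\times$, and there are boundedly many modules of this dimension. Hence each $L$ underlies boundedly many extensions of $K$.
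\end{proof}

\end{document}
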